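# Instance-optimal estimation of von Neumann entropy by adaptive identification of a moment cutoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** Estimating the von Neumann entropy of a $d$-dimensional state takes nearly $d^2$ copies in the worst case. Kato et al. recently showed that an estimator can stop after $\tilde O(\hat\lambda^{-2}\varepsilon^{-2})$ copies, where $\hat\lambda$ is a cutoff below which the eigenvalues have negligible weight. We determine how early any estimator can stop. The answer is governed by a *moment cutoff*, which measures how precisely the power sums $\operatorname{tr}\rho^j$ must be known to fix the entropy. We give one algorithm that matches, on every state, the best always-correct estimator designed for that state's spectrum. The comparison holds up to polylogarithmic factors, a 1% change in accuracy and an additive $\varepsilon^{-2}$. The cost is at most $\tilde O(\hat\lambda^{-2}+\varepsilon^{-2})$ and can be polynomially smaller. At constant accuracy it is $\tilde O(r^{4/3})$ for flat states of rank $r$, and $\tilde O(d)$ for a half-depolarized pure state. The lower bound rests on an indistinguishability theorem for arbitrary pairs of spectra with close power sums.

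## I. Introduction

### A. Background

The worst-case cost of estimating $S(\rho)=-\operatorname{tr}[\rho\log\rho]$ from copies of an unknown state has recently been settled. For accuracy $\varepsilon$ in dimension $d$, it is

$$\Theta\!\left(\frac{d^2}{\varepsilon\log^2 d\,(1+\varepsilon\log^2 d)}+\frac{\log^2 d}{\varepsilon^2}\right)\tag{1}$$

copies, by results of Chen, Gao and Wang [2] and of Wang [3]. This is exponential in the number of qubits, and the optimal estimator spends it on every input.

Kato et al. [1] proposed to let the state determine the cost. Their algorithm finds a cutoff $\hat\lambda_\eta$ below which the eigenvalues have total weight at most $\eta<\varepsilon/\log d$. It then estimates the entropy by quantum singular value transformation, using $\tilde O(\hat\lambda_\eta^{-2}\varepsilon^{-2})$ copies in total.

Such a cutoff helps only when the tail of the spectrum is light. A pure state mixed equally with $I/d$ has about half of its weight on eigenvalues $1/(2d)$, so the cost is again of order $d^2$. Yet a second moment suffices to show that this tail is flat, and a flat tail has known entropy. This raises two questions. How few copies can an always-correct estimator use on a given spectrum? Can a single estimator achieve this on all spectra?

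### B. Summary of the work

We answer both questions through a state-dependent quantity $\mathcal N_\varepsilon(\rho)$, defined from power sums alone. Theorem 2 states the following.

* One algorithm, given no spectral information, stops after $\tilde O(\mathcal N_{0.99\varepsilon}(\rho)+\varepsilon^{-2})$ copies.
* For every $\rho$, every always-correct estimator needs $\Omega(\mathcal N_\varepsilon(\rho)/\log^8d)$ copies on the spectrum of $\rho$.

The additive $\varepsilon^{-2}$ is also necessary, up to logarithms, unless the varentropy of $\rho$ is small (Lemma 9). Table I compares the resulting guarantees with earlier ones.

| State | Ref. [1] | Minimax rate [2,3] | This work |
|---|---|---|---|
| Arbitrary | $\hat\lambda_\eta^{-2}\varepsilon^{-2}$ | $d^2/\varepsilon$ | at most $\hat\lambda_\eta^{-2}$ |
| Rank $r$ | $r^2\varepsilon^{-4}$ | $r^2/\varepsilon$ (rank promised) | $r^2/\varepsilon$ |
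| Flat, rank $r$ | $r^2\varepsilon^{-2}$ | $r^2/\varepsilon$ (rank promised) | $r^{4/3}\varepsilon^{-2/3}$ |
| $k$ distinct nonzero eigenvalues, all $\Theta(1/r)$ | $r^2\varepsilon^{-2}$ | $r^2/\varepsilon$ (rank promised) | $(r^{2k}/\varepsilon)^{2/(2k+1)}$ |
| $\frac12\rho_0+\frac12I/d$, $\operatorname{rank}\rho_0=r\le d/2$ | $d^2\varepsilon^{-2}$ | $d^2/\varepsilon$ | $rd/\varepsilon$ |

**Table I.** Guaranteed numbers of copies, without logarithmic factors. The last two columns omit an additive $\varepsilon^{-2}$. Our algorithm is not told which row applies.

We count copies only. Our algorithm measures many copies jointly, and we make no comparison with Ref. [1] in workspace or gate count.

### C. Relation to prior works

The adaptive problem and the dyadic search over scales come from Ref. [1]. Worst-case estimators based on weak Schur sampling appear in Refs. [2,4–6]. In particular, Refs. [2,6] use unbiased polynomial estimators and control their variance by the quantum Hoeffding decomposition [7]. Our Lemma 1 is a Poissonized form of that decomposition, and the permutation count in Lemma 3 also occurs in Ref. [2]. We use the decomposition in the opposite direction as well, to bound the sensitivity of *every* test.

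The known lower bounds [3,8,9] treat specially constructed spectra or ensembles, and Refs. [3,8] use moment matching. They give no bound for an arbitrary prescribed spectrum, which Theorem 7 provides. Instance-optimal bounds are known for certifying a known state [10,11], a different task.

Classically, P. Valiant [12] paired a moment-based indistinguishability theorem with a tester that searches over all distributions consistent with the data. We follow that plan. Optimizing over fractional histograms follows Ref. [13], and our basic statistic is an analogue of the Good–Toulmin estimator [14].

## II. Preliminary

### A. Problem setup

Throughout, $d\ge2$ and $0<\varepsilon\le1/4$. Let $p=(p_1,\dots,p_d)$ be the spectrum of $\rho$. Write $h(x)=-x\log x$ and $S(q)=\sum_ih(q_i)$. As in Ref. [1], let

$$C(\tau)=\sum_{p_i\le\tau}p_i,\qquad\lambda_\eta=\sup\{\tau\in(0,1]:C(\tau)\le\eta\}.$$

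The cutoff found in Ref. [1] satisfies $\hat\lambda_\eta\le\lambda_\eta$.

An estimator may request copies one at a time, measure them in any way, and decide when to stop. It is *$\varepsilon$-correct* if, on every $d$-dimensional state, its output is within $\varepsilon$ of the entropy with probability at least $2/3$.

Let $\mathrm{OPT}_\varepsilon(\rho)$ be the least $n$ such that some $\varepsilon$-correct estimator stops within $n$ copies, with probability at least $9/10$, on every state with spectrum $p$. This benchmark may be tailored to $p$, but not to an eigenbasis.

### B. Poissonized weak Schur sampling

Weak Schur sampling [15] measures the isotypic projectors $\Pi_\xi$ of the symmetric group on $N$ copies, where $\xi$ ranges over partitions of $N$. They satisfy $\operatorname{tr}[\Pi_\xi Y^{\otimes N}]=\dim(\xi)s_\xi(Y)$, with $s_\xi$ the Schur polynomial in the eigenvalues of $Y$. For a nonnegative vector $x$, define the probability distribution

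$$P_x(\xi)=e^{-\sum_ix_i}\,\frac{\dim(\xi)\,s_\xi(x)}{|\xi|!}.$$

It is unchanged by permuting $x$ or appending zeros. If $N$ is Poisson with mean $n$, the outcome has law $P_{np}$.

Let $t(\xi)$ be a complex statistic growing at most exponentially in $|\xi|$. Put $O_N=\sum_{\xi\vdash N}t(\xi)\Pi_\xi$ and

$$F_t(Y)=e^{-\operatorname{tr}Y}\sum_{N\ge0}\frac{\operatorname{tr}[O_NY^{\otimes N}]}{N!}.$$

This is an entire function of the matrix $Y$ that depends only on its eigenvalues. At $X=\operatorname{diag}(x)$ it equals $\mathbb E_{P_x}t$.

**Lemma 1 (Variance identity).** Expand $F_t(X+\sqrt XG)=\sum_\alpha a_\alpha G^\alpha$ in monomials of the entries of a matrix $G$. Then

$$\operatorname{Var}_{P_x}t=\sum_{\alpha\ne0}\alpha!\,|a_\alpha|^2 .$$

*Proof.* We use the Bargmann isometry [16]. Give $G$ independent standard complex Gaussian entries, so that the monomials are orthogonal with squared norms $\alpha!$. It suffices to show $\mathbb E|F_t(X+\sqrt XG)|^2=\mathbb E_{P_x}|t|^2$.

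Let $B_N=O_N\sqrt X^{\otimes N}$ and $\Psi(W)=\sum_N\operatorname{tr}[B_NW^{\otimes N}]/N!$. Then

$$F_t(X+\sqrt XG)=e^{-\operatorname{tr}X-\operatorname{tr}\sqrt XG}\,\Psi(\sqrt X+G).$$

Shifting the Gaussian integral gives $\mathbb E|F_t(X+\sqrt XG)|^2=e^{-\operatorname{tr}X}\mathbb E|\Psi(G)|^2$. Since $B_N$ commutes with permutations, Wick's formula gives

$$\mathbb E|\operatorname{tr}[B_NG^{\otimes N}]|^2=N!\operatorname{tr}[O_N^\dagger O_NX^{\otimes N}].$$

Summing over $N$ proves the claim. ∎

## III. Results overview

### A. Moment cutoff

Call a probability vector $q\in\mathbb R^d$ a *$\tau$-twin* of $p$ if

$$\Big|\sum_iq_i^j-\sum_ip_i^j\Big|\le\tau^j\qquad\text{for all integers }j\ge2.\tag{2}$$

Letting $j\to\infty$ shows that $p$ and $q$ have the same entries above $\tau$, with multiplicity. The remaining entries, which we call the *tails*, therefore have the same number and the same total weight $C(\tau)$.

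Let $\omega(\tau)$ be half the diameter of $\{S(q):q\text{ is a }\tau\text{-twin of }p\}$. It is nondecreasing, and $\omega(1)=\frac12\log d>\varepsilon$. Define the *moment cutoff* and its cost by

$$\theta_\varepsilon=\sup\{\tau:\omega(\tau)\le\varepsilon\},\qquad\mathcal N_\varepsilon(\rho)=\sup_{\tau>\theta_\varepsilon}\frac{C(\tau)}{\tau^2}.\tag{3}$$

A tail of weight $C$ contributes between $C\log(1/C)$ and $C\log(d/C)$ to the entropy. Hence

$$\omega(\tau)\le\tfrac12C(\tau)\log d,\qquad\theta_\varepsilon\ge\lambda_{2\varepsilon/\log d}\ge\frac{2\varepsilon}{d\log d}.\tag{4}$$

So the moment cutoff is never below the spectral cutoff. It can be much larger, because it allows a heavy tail whenever the moments of that tail determine its entropy.

### B. Main theorem

Fix a slack $0<\beta\le\varepsilon/2$ and put $\Lambda=\log(d/\beta)$. The notation $\tilde O$ hides powers of $\Lambda$.

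**Theorem 2 (Instance-optimal entropy estimation).** For every $d$-dimensional state $\rho$ and every $\vartheta\in(0,1/10]$, the following hold.

(i) With probability at least $1-\vartheta$, Algorithm 1 returns a value within $\varepsilon$ of $S(\rho)$ and uses

$$O\big(\Lambda^{12}\,(\mathcal N_{\varepsilon-\beta}(\rho)+\beta^{-2})\log\vartheta^{-1}\big)$$

copies. Its only classical inputs are $d,\varepsilon,\beta,\vartheta$.

(ii) $\mathrm{OPT}_\varepsilon(\rho)=\Omega(\mathcal N_\varepsilon(\rho)/\log^8d)$.

In particular, with $\beta=\varepsilon/100$ and $\vartheta=1/10$, the algorithm uses $\tilde O(\mathrm{OPT}_{0.99\varepsilon}(\rho)+\varepsilon^{-2})$ copies on every $\rho$.

We have not optimized the logarithms, and they need not affect the worst case. One can switch to the estimator of Ref. [2] as soon as Algorithm 1 would exceed that estimator's budget. The combined cost is at most a constant times the smaller of Eq. (1) and the bound in (i), at constant failure probability.

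## IV. Identification algorithm for the moment cutoff

Let $\mathcal M$ be the set of nonnegative measures on $[0,1]$ with total mass $d$ and first moment $1$. It contains the true spectrum $\nu=\sum_i\delta_{p_i}$. For $\nu'\in\mathcal M$, define

$$H(\nu')=\int h\,d\nu',\qquad Z_{\nu'}(u)=\int e^{-ux}d\nu',\qquad\Xi_{\nu'}(\tau)=\int\frac{x\,d\nu'}{(x+\tau)^2},$$

and $\bar\Xi_{\nu'}(\tau)=\Xi_{\nu'}(\tau)+1/\tau$. We omit the subscript when $\nu'=\nu$. The function $\bar\Xi$ is decreasing, and $\bar\Xi(\tau)\le a^2\bar\Xi(a\tau)$ for $a\ge1$.

### A. Estimation of the heat trace

Let $\hat\chi_\xi(j)$ be the character of $\xi\vdash N$ on a $j$-cycle, divided by $\dim\xi$. We estimate $Z(u)=\operatorname{tr}e^{-u\rho}$ by

$$\hat Z_u(\xi)=d+\sum_{j=1}^N\binom Nj\Big(-\frac un\Big)^j\hat\chi_\xi(j).\tag{5}$$

**Lemma 3 (Heat-trace estimator).** Under $P_{np}$, the estimator $\hat Z_u$ has mean $Z(u)$. If $\operatorname{Re}u\ge\kappa|u|>0$ and $n\ge300\kappa^{-2}\bar\Xi(1/|u|)$, then

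$$\operatorname{Var}\hat Z_u=O\big(\kappa^{-4}\,\Xi(1/|u|)/n\big).$$

*Proof.* We have $|\hat Z_u|\le d+(1+|u|/n)^N$, so Lemma 1 applies. The operator $\sum_\xi\hat\chi_\xi(j)\Pi_\xi$ is the average of the $j$-cycles. Its trace against $Y^{\otimes N}$ is $\operatorname{tr}(Y^j)(\operatorname{tr}Y)^{N-j}$. Thus $F_{\hat Z_u}(Y)=\operatorname{tr}e^{-uY/n}$, which gives the mean.

Take $\rho$ diagonal and $G$ Gaussian. The variance is $\sum_{m\ge1}\mathbb E|F_m|^2$, where $F_m$ is the part of $\operatorname{tr}\exp[-u(\rho+\sqrt{\rho/n}\,G)]$ of degree $m$ in $G$. Expanding the logarithm of the characteristic polynomial in Cauchy's formula gives

$$F_m=\frac{-u}{2\pi i\,m}\oint e^{-uz}\operatorname{tr}[(D_zG)^m]\,dz,\qquad D_z=(z-\rho)^{-1}\sqrt{\rho/n}.$$

Open the contour into the two rays $z=-m/|u|+re^{\pm i\kappa/2}$, $r\ge0$. On these rays $\operatorname{Re}(uz)\ge-m+\kappa|u|r/2$, so $\int|ue^{-uz}||dz|\le4e^m/\kappa$. Also $|z-p_i|\ge\kappa(p_i+m/|u|)/3$. The numbers $y_i=|(D_z)_{ii}|^2$ therefore satisfy

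$$\sum_iy_i\le s:=\frac{9\,\Xi(1/|u|)}{\kappa^2n}\le\frac1{32},\qquad m\max_iy_i\le\frac{9|u|}{4\kappa^2n}\le\frac1{32}.$$

Let $\mathsf c$ be an $m$-cycle. Wick's formula writes $\mathbb E|\operatorname{tr}(D_zG)^m|^2$ as a sum over $\pi\in S_m$. The term for $\pi$ has one factor $\sum_iy_i^\ell$ for each $\ell$-cycle of $\pi^{-1}\mathsf c\pi\mathsf c^{-1}$. Each permutation occurs as this commutator at most $m$ times. The generating function for cycle counts in $S_m$ then gives

$$\mathbb E|\operatorname{tr}(D_zG)^m|^2\le m\prod_{l=0}^{m-1}\big(s+l\max_iy_i\big)\le ms\,16^{1-m}.$$

By Minkowski's inequality, $\mathbb E|F_m|^2=O(s\kappa^{-2}(e^2/16)^m)$. This is summable in $m$. ∎

### B. Iterative search algorithm

Let $A$ be a large absolute constant and $c_0$ a small one. The constant $A_0$ is fixed in the proof of Lemma 4. Set

$$J=\lceil\log_2(2d)\rceil,\qquad R=4J,\qquad\tau_l=2^{-l}c_0\beta/\Lambda^2 .$$

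Note that $2\le J\le1.5\Lambda$. Let $l_{\max}=O(\Lambda)$ be the least $l\ge0$ with $3R\tau_l<\beta/(d\log d)$. We probe $Z$ on the region $U_\tau$ with tolerance $\sigma$:

$$U_\tau=\Big\{u\in\mathbb C:\ \frac\beta2\le|u|\le\frac3\tau,\ \operatorname{Re}u\ge\frac{|u|}{6J}\Big\},\qquad\sigma(u)=\frac{\min\{1,\beta|u|\}}{12\Lambda}.$$

For $l\le l_{\max}$, fix a net $V_l\subset U_{\tau_l}$ of mesh $\beta^2/(200\Lambda)$ and size $e^{O(\Lambda)}$.

> **Algorithm 1: Iterative search and estimation.**
> Set $\Gamma_0=2\tau_0^{-2}$ and $B=\lceil A(\Lambda+\log\vartheta^{-1})\rceil$. For $l=0,\dots,l_{\max}$:
>
> 1. Set $n_l=A\Lambda^6(\Gamma_l+\beta^{-2})$. Draw $B$ independent outcomes from $P_{n_lp}$.
> 2. For each $u\in V_l$, let $\tilde Z(u)$ be the median of the $B$ values of Eq. (5), taken separately in the real and imaginary parts.
> 3. Let $\mathcal C_l=\{\nu'\in\mathcal M:|Z_{\nu'}(u)-\tilde Z(u)|\le\sigma(u)/4\text{ for all }u\in V_l\}$. Abort if it is empty.
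> 4. If the interval $H(\mathcal C_l)$ has length at most $2\varepsilon$, return its midpoint.
> 5. Otherwise choose any $\nu'\in\mathcal C_l$ and set $\Gamma_{l+1}=4A_0\bar\Xi_{\nu'}(\tau_l)$.

The same $B$ outcomes serve all $u$. Step 4 optimizes a linear functional over a convex set. Step 5 lets the data determine the next sample size.

**Lemma 4 (Validity of the rounds).** With probability at least $1-\vartheta$, every executed round satisfies the following.

(a) $\nu\in\mathcal C_l$, and the round uses at most $2Bn_l$ copies.

(b) Every $\nu'\in\mathcal C_l$ has $|Z_{\nu'}-Z|\le\sigma$ throughout $U_{\tau_l}$.

(c) If Step 5 is reached, then $\bar\Xi(\tau_{l+1})\le\Gamma_{l+1}\le4A_0^2\bar\Xi(\tau_l)$.

*Proof.* We argue by induction, assuming $\Gamma_l\ge\bar\Xi(\tau_l)$. This holds for $l=0$.

For $u\in U_{\tau_l}$ we have $\bar\Xi(1/|u|)\le9\Gamma_l$ and $\Xi(1/|u|)\le|u|^2$. Lemma 3 with $\kappa=1/(6J)$ gives $\operatorname{Var}\hat Z_u\le\sigma(u)^2/512$ when $A$ is large. By Chebyshev's and Hoeffding's inequalities, $|\tilde Z(u)-Z(u)|\le\sigma(u)/4$ except with probability $e^{-\Omega(B)}$. The Poisson number of copies exceeds $2Bn_l$ with probability $e^{-\Omega(B)}$. A union bound over nets and rounds gives (a).

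On the net, (a) implies $|Z_{\nu'}-Z|\le\sigma/2$. The functions $Z_{\nu'}$, $Z$ and $\sigma$ are 1-Lipschitz on the right half-plane, and $\sigma\ge\beta^2/(24\Lambda)$ on $U_{\tau_l}$. This gives (b).

For (c), first note that $0\le e^{-ux}-1+ux\le u^2x/2$ for $x\in[0,1]$ and $u\ge0$. Hence

$$|Z_{\nu'}(u)-Z(u)|\le u^2/2\qquad(u\ge0).\tag{6}$$

With (b), this gives $|Z_{\nu'}-Z|\le1$ on $[0,1/\tau]$, where $\tau=\tau_l$. Now consider

$$\int_0^{1/\tau}\big[Z_{\nu'}(u)-Z_{\nu'}(1/\tau)\big]du=\int\frac{1-(1+x/\tau)e^{-x/\tau}}{x}\,d\nu'.$$

The left side differs from its value at $\nu$ by at most $2/\tau$. The ratio of the right integrand to $x/(x+\tau)^2$ is a positive continuous function of $x/\tau$, with limits $1/2$ at zero and $1$ at infinity. So $A_0^{-1}\le\bar\Xi_{\nu'}(\tau)/\bar\Xi(\tau)\le A_0$ for an absolute constant $A_0$. Together with $\bar\Xi(\tau/2)\le4\bar\Xi(\tau)$, this proves (c) and continues the induction. ∎

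## V. Estimation of von Neumann entropy

The stopping rule refers to measures, whereas the moment cutoff refers to twins. The next lemma connects them.

**Lemma 5 (From consistent measures to twins).** Let $\tau\le\tau_0$, and let $\nu'\in\mathcal M$ satisfy $|Z_{\nu'}-Z|\le\sigma$ on $U_\tau$. Then $p$ has a $3R\tau$-twin $q$ with $|S(q)-H(\nu')|\le\beta$.

*Proof.* Put $\Delta=\nu'-\nu$ and $y=x/\tau$. We replace the tail of $\nu$ by that of $\nu'$ using the smooth cutoff

$$\phi(y)=e^{-y}\sum_{l<J}\frac{y^l}{l!},$$

and then round the result. Chernoff's bounds for a Poisson variable give

$$\phi(y)\le2^Je^{-y/2},\qquad(1-\phi(y))e^{-y}\le2^{-J}.\tag{7}$$

*Moments.* For $v\in[0,1]$ and $l<2J$,

$$e^{-(1+v)y}\frac{y^l}{l!}=\frac1{2\pi i}\oint_{|w|=1-1/(2J)}e^{-(1+v-w)y}\,\frac{dw}{w^{l+1}}.$$

Every point $(1+v-w)/\tau$ lies in $U_\tau$, and $|w|^{-l}\le e$. So the integral of the left side against $\Delta$ has modulus at most $e/(12\Lambda)$. For $0\le j\le J$, the function $\phi(y)y^je^{-vy}$ is a sum of $J$ such terms, with coefficients at most $R^j$. Therefore

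$$\Big|\int\phi\,y^je^{-vy}d\Delta\Big|\le\frac{R^j}2,\qquad\int_{y>R}\phi\,y^j\,d|\Delta|\le\frac{R^j}2.\tag{8}$$

The second bound follows from Eq. (7), the total mass bound $|\Delta|([0,1])\le2d\le2^J$, and $(4/e^2)^J\le1/2$.

Let $a=R\tau$. Let $\mu$ and $\mu'$ be the restrictions to $[0,a]$ of the nonnegative measures $\nu$ and $(1-\phi)\nu+\phi\nu'$. By Eq. (8),

$$\Big|\int x^j\,d(\mu'-\mu)\Big|\le a^j\qquad(0\le j\le J).\tag{9}$$

*Entropy.* Define

$$g(y)=\int_0^1\frac{e^{-sy}-1+sy}{s^2}\,ds,\qquad E(y)=\int_1^\infty\frac{e^{-sy}}{s^2}\,ds .$$

Comparing second derivatives and values at zero shows that

$$h(\tau y)=\tau\big[1+c_\tau y-g(y)-E(y)\big],\qquad c_\tau=\log(1/\tau)+O(1).$$

We integrate this against $(1-\phi)\Delta$, term by term.

* The affine part integrates to zero against $\Delta$. By Eq. (8), its integral against $\phi\Delta$ is $O(\tau R\log(1/\tau))$.
* We have $\tau\int g\,d\Delta=\int_0^{1/\tau}(Z_{\nu'}-Z)(u)\,u^{-2}du$. The range $u\le\beta/2$ contributes at most $\beta/4$, by Eq. (6). The rest contributes at most $\beta[1+\log(2/\beta^2)]/(12\Lambda)\le\beta/4$.
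* By Taylor's formula, $g(y)$ is a mixture of the functions $y^2e^{-vy}$, $v\in[0,1]$, of total weight $1/2$. So $|\int\phi g\,d\Delta|\le R^2$.
* Since $0\le E(y)\le e^{-y}$, Eq. (7) gives $|\int(1-\phi)E\,d\Delta|\le1$.

Also $|\int_{y>R}h\phi\,d\Delta|\le\tau R\log(1/\tau)$, by Eq. (8). Altogether,

$$\Big|H(\nu')-S(p)-\int h\,d(\mu'-\mu)\Big|\le\frac\beta2+O\big(\tau R^2+\tau R\log(1/\tau)\big).\tag{10}$$

*Rounding.* The measure $\mu$ consists of some number $k$ of unit atoms and has first moment $C(a)$. We modify $\mu'$ in three steps.

1. Make its total mass equal to $k$, by scaling it down or adding mass at zero. By Eq. (9), at most one unit of mass is added or removed.
2. Cut it into $k$ consecutive blocks of unit mass, and collapse each block to its mean. This preserves the first moment.
3. The first moment is now within $2a$ of $C(a)\in[0,ka]$. Make it equal to $C(a)$ by moving the $k$ points within $[0,a]$, through a total distance of at most $2a$.

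Join these $k$ points with the eigenvalues of $\rho$ above $a$. This gives a probability vector $q\in\mathbb R^d$.

Steps 1 and 2 each change the integral of an increasing function $f$ with $f(0)=0$ by at most $f(a)$. Step 3 changes the $j$th power sum by at most $2ja^j$. For $2\le j\le J$, the power sums of $q$ and $p$ thus differ by at most $(3+2j)a^j\le(3a)^j$. For $j>J$, they differ by at most $da^j\le(2a)^j$. Hence $q$ is a $3a$-twin.

The three steps change the entropy by at most $2h(a)+2a\log(d/(2a))$. For Step 3 we used concavity and $|h(x)-h(x')|\le h(|x-x'|)$, valid for $|x-x'|\le1/2$. With Eq. (10), the total error is

$$\beta/2+O\big(\tau R^2+\tau R\log(d/\tau)\big).$$

This is at most $\beta$ for all $\tau\le c_0\beta/\Lambda^2$ when $c_0$ is small. ∎

*Proof of Theorem 2(i).* Assume the event of Lemma 4. Since $\nu\in\mathcal C_l$, any returned midpoint is within $\varepsilon$ of $S(\rho)$.

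Write $\theta=\theta_{\varepsilon-\beta}$ and $\mathcal N=\mathcal N_{\varepsilon-\beta}(\rho)$. If $3R\tau_l<\theta$, Lemma 5 shows that $H(\mathcal C_l)$ has length at most $2\omega(3R\tau_l)+2\beta\le2\varepsilon$, so the algorithm stops. By Eq. (4), this happens no later than round $l_{\max}$.

Round $l+1$ is therefore executed only if $\tau_l\ge\theta/(3R)$. In that case $\Gamma_{l+1}=O(R^2\bar\Xi(\theta))$.

It remains to bound $\bar\Xi(\theta)$. Grouping the eigenvalues dyadically gives

$$\Xi(\theta)\le4\sum_{m=1}^{O(\Lambda)}\frac{C(2^m\theta)}{(2^m\theta)^2}=O(\Lambda\mathcal N).$$

For $\tau>\theta$, Eq. (4) gives $C(\tau)>2\beta/\log d$. Hence $\mathcal N\ge2\beta/(\theta^2\log d)$, and so $1/\theta\le\mathcal N+\Lambda/\beta$.

Since also $\Gamma_0=O(\Lambda^4\beta^{-2})$, every executed round has $n_l=O(\Lambda^{10}(\mathcal N+\beta^{-2}))$. Multiplying by $2B(l_{\max}+1)$ gives the stated bound. ∎

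## VI. Optimality on every spectrum

We show that twins are hard to distinguish. The first step shows that the gradient of any acceptance probability is nearly a low-degree polynomial of the small eigenvalues. The second step joins two twins by a path along which the low moments stay constant, so that this polynomial contributes nothing.

### A. Gradient of a test

**Lemma 6 (Polynomial gradient).** Let $t$ take values in $[0,1]$, and put $F(x)=\mathbb E_{P_x}t$. Let $I$ be a set of indices with $x_i\le b$ for $i\in I$. Suppose that, for some $\gamma>0$ and integer $K\ge1$,

$$\sum_{i\in I}x_i>\gamma/2,\qquad Kb\le\gamma/4,\qquad b\le\sqrt\gamma/4 .$$

Then there is a polynomial $Q$ of degree less than $K$, with $|Q|\le8/\sqrt\gamma$ on $[0,b]$, such that

$$\sqrt{x_i}\,|\partial_iF(x)-Q(x_i)|\le(2b/\sqrt\gamma)^K\qquad(i\in I).$$

*Proof.* The admissible polynomials form a compact set. By continuity, we may therefore assume that the $x_i$, $i\in I$, are distinct and positive. For nonempty $W\subseteq I$, define the divided difference of the gradient and the weight

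$$g[W]=\sum_{i\in W}\frac{\partial_iF(x)}{\prod_{j\in W\setminus\{i\}}(x_i-x_j)},\qquad x_W=\prod_{i\in W}x_i .$$

Choose a cyclic order $(i_1,\dots,i_m)$ of $W$. In Lemma 1, set all entries of $G$ to zero except $G_{i_1i_2},\dots,G_{i_mi_1}$. The $W$-block of $X+\sqrt XG$ then has characteristic polynomial

$$\prod_{i\in W}(z-x_i)-w,\qquad w=\sqrt{x_W}\,G_{i_1i_2}\cdots G_{i_mi_1}.$$

To first order in $w$, its root $x_i$ moves by $w/\prod_{j\in W\setminus\{i\}}(x_i-x_j)$. So the monomial $G_{i_1i_2}\cdots G_{i_mi_1}$ has coefficient $\sqrt{x_W}\,g[W]$. Different sets and different cyclic orders give different monomials. Lemma 1 now yields

$$\sum_{\emptyset\ne W\subseteq I}(|W|-1)!\;x_W\,g[W]^2\le\operatorname{Var}t\le1.\tag{11}$$

Draw $i_1,\dots,i_K$ from $I$ without replacement, with probabilities proportional to $x_i$. Put $W_m=\{i_1,\dots,i_m\}$. The remaining weight is always at least $\gamma/4$, so $\Pr[W_m=W]\le m!\,x_W(4/\gamma)^m$. By Eq. (11), for $m\le K$ and each $i\in I$,

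$$\mathbb E\,g[W_m]^2\le m(4/\gamma)^m,\qquad\mathbb E\big[\mathbf 1_{i\notin W_K}\,x_i\,g[W_K\cup\{i\}]^2\big]\le(4/\gamma)^K.\tag{12}$$

Let $Q$ be the average of the Newton interpolants:

$$Q(z)=\mathbb E\sum_{m=1}^Kg[W_m]\prod_{j\in W_{m-1}}(z-x_j).$$

On $[0,b]$, the first bound in Eq. (12) gives

$$|Q|\le\frac2{\sqrt\gamma}\sum_m\sqrt m\,2^{1-m}\le\frac8{\sqrt\gamma}.$$

The interpolation error at $x_i$ is zero if $i\in W_K$. Otherwise it equals $g[W_K\cup\{i\}]\prod_{j\in W_K}(x_i-x_j)$. The second bound in Eq. (12) and the Cauchy–Schwarz inequality finish the proof. ∎

### B. Indistinguishability of twins

We use the Steinitz lemma in the form of Ref. [17]. It states that finitely many vectors in the unit ball of any norm on $\mathbb R^K$, with sum zero, can be ordered so that every partial sum has norm at most $K$.

**Theorem 7 (Indistinguishability of twins).** There is an absolute constant $c>0$ with the following property. If $q$ is a $\tau$-twin of $p$ and

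$$n\le\frac{c\,C(\tau)}{\tau^2\log^8d},$$

then $P_{np}$ and $P_{nq}$ have total variation distance at most $1/100$.

*Proof.* Put $\gamma=nC(\tau)$ and $L=n\tau$. Order $p$ and $q$ so that their entries above $\tau$ coincide. Then $\frac12\|p-q\|_1\le C(\tau)$, so the distance is at most $\gamma$. We may thus assume $\gamma>1/100$. Set

$$K=\lceil2\log_2d\rceil,\qquad b=8(K+2)K^2L,\qquad\zeta=Kb/\sqrt\gamma .$$

The hypothesis says that $L^2\le c\gamma/\log^8d$, so $\zeta=O(\sqrt c)$. Choose $c$ so that $\zeta\le1/4000$. Then $b\le\sqrt\gamma/4$ and $Kb\le10\zeta\gamma\le\gamma/4$. Also $\gamma\le dL$ and $L\le\sqrt\gamma$ imply $b\le\sqrt\gamma\le d$.

Fix a test $t$ with values in $[0,1]$, and let $F$ be its acceptance probability. We bound the change of $F$ along a path from $np$ to $nq$.

*Moving the tail.* For each tail index $i$, form the vector $((q_i^j-p_i^j)/\tau^j)_{j=1}^K$. These vectors lie in $[-1,1]^K$, and by Eq. (2) so does their sum. Append the negative of the sum, apply the Steinitz lemma in the maximum norm, and delete the appended vector. In the resulting order, move the tail coordinates one at a time, linearly from $np_i$ to $nq_i$.

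Let $\delta_j$ be the change so far in the $j$th power sum. At all times,

$$|\delta_j|\le(K+2)L^j\qquad(1\le j\le K).\tag{13}$$

In particular, the weight of the tail stays above $\gamma/2$.

*Cancelling the moment changes.* We add $K$ auxiliary coordinates that absorb the $\delta_j$. Let $T(z)=T_K(2z/b-1)$, where $T_K$ is the Chebyshev polynomial. On polynomials of degree at most $K$, define $(\mathcal Df)(z)=(f(z)-f(0))/z$. By Markov's inequality for polynomial derivatives, $\|\mathcal D\|\le2K^2/b$ in the supremum norm on $[0,b]$. Put

$$T_\delta=\exp\Big(\sum_{j=1}^K\frac{\delta_j}{j}\mathcal D^j\Big)T .$$

By Eq. (13), the exponent has norm less than $1/2$. Hence $\|T_\delta-T\|\le e^{1/2}-1<1$. So $T_\delta$ alternates in sign at the $K+1$ extremal points of $T$. It therefore has $K$ simple zeros in $(0,b)$, depending smoothly on $\delta$. These zeros are the auxiliary coordinates.

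The polynomial $T_\delta$ is the polynomial part of $T(z)\exp(\sum_j\delta_jz^{-j}/j)$. Thus

$$\log\frac{T_\delta(z)}{T(z)}=\sum_{j=1}^K\frac{\delta_j}{jz^j}+O(z^{-K-1})\qquad(z\to\infty).$$

Comparing coefficients shows that the $j$th power sum of the zeros of $T_\delta$ is that of $T$ minus $\delta_j$, for every $j\le K$.

*The path.* It has three parts.

1. Move the auxiliary coordinates linearly from zero to the zeros of $T$.
2. Move the tail as above, with the auxiliary coordinates following the zeros of $T_\delta$.
3. Move the auxiliary coordinates linearly back to zero.

The endpoints have laws $P_{np}$ and $P_{nq}$. Intermediate points need not be normalized or $d$-dimensional, since $P_x$ is defined for every nonnegative vector.

Let $I$ consist of the tail and auxiliary indices. Lemma 6 applies at every point of the path and gives, almost everywhere,

$$|\dot F|\le\Big|\sum_{i\in I}Q(x_i)\dot x_i\Big|+2\Big(\frac{2b}{\sqrt\gamma}\Big)^K\sum_{i\in I}\Big|\frac{d}{ds}\sqrt{x_i}\Big|.\tag{14}$$

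The first term vanishes in part 2, because the first $K$ power sums are constant and $\deg Q<K$. In parts 1 and 3 together, it integrates to at most $16Kb/\sqrt\gamma=16\zeta$.

For the second term, consider the move of one tail coordinate $w$. Each $\delta_j$ has degree at most $j$ in $w$, and $\mathcal D^{K+1}=0$. So $T_\delta(z)$ has degree at most $K$ in $w$. Apart from finitely many $z$, each $z\in(0,b)$ is therefore visited at most $K$ times in total by the auxiliary coordinates. Integrating this count shows that their square roots have total variation at most $K\sqrt b$ during the move.

Over the whole path, the square roots of all coordinates thus have total variation at most

$$\big(2K+d(K+1)\big)\sqrt b\le3dK\sqrt b .$$

Integrating Eq. (14), and using $b\le d$ and $2^K\ge d^2$, we obtain

$$|F(np)-F(nq)|\le16\zeta+6d^{3/2}K(2\zeta/K)^K\le40\zeta\le1/100 .$$

The test was arbitrary, so the theorem follows. ∎

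*Proof of Theorem 2(ii).* Take an estimator attaining $n_0=\mathrm{OPT}_\varepsilon(\rho)$, and fix $\tau>\theta_\varepsilon$. There are $\tau$-twins $q,q'$ of $p$ whose entropies differ by more than $2\varepsilon$. Suppose that $n=12n_0$ satisfies the hypothesis of Theorem 7.

Draw $N$ from the Poisson law of mean $n$, and apply one Haar-random unitary to all $N$ copies. Run the estimator, declaring a timeout if it asks for more copies. The averaged input commutes with both the unitary and permutation actions, so it is a combination of the $\Pi_\xi$. The result is therefore a randomized function of the weak Schur outcome. By Theorem 7, its laws under $p$ and under either twin differ by at most $0.01$.

Since $\Pr[N<n_0]\le0.01$, a timeout has probability at most $0.11$ under $p$, and at most $0.12$ under $q$. By correctness, the output is within $\varepsilon$ of $S(q)$ with probability at least $2/3-0.12$ under $q$. Under $p$, this event has probability at least $2/3-0.13>1/2$.

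The same holds for $q'$, but the two events are disjoint. This contradiction gives $12n_0>cC(\tau)/(\tau^2\log^8d)$. Taking the supremum over $\tau>\theta_\varepsilon$ completes the proof. ∎

## VII. Impact of the moment cutoff

### A. Analytical examples

The next lemma, together with Theorem 2 at $\beta=\varepsilon/2$, gives the last column of Table I.

**Lemma 8 (Bounds on the cost).**

(a) Every state satisfies $\mathcal N_\varepsilon\le\lambda_{2\varepsilon/\log d}^{-2}$. A state of rank $r$ satisfies $\mathcal N_\varepsilon\le r^2\log d/(2\varepsilon)$.

(b) If $\rho$ has at most $k$ distinct nonzero eigenvalues, the smallest being $v$, then

$$\mathcal N_\varepsilon\le4\Big(\frac{3+\log d}{\varepsilon v^{2k}}\Big)^{2/(2k+1)}.$$

(c) If $\rho=(1-s)\rho_0+sI/d$, with $0<s\le1$ and $\operatorname{rank}\rho_0\le r$, then $\mathcal N_\varepsilon\le rd/(s\varepsilon)$.

*Proof.* We always have $\mathcal N_\varepsilon\le\theta_\varepsilon^{-2}$.

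(a) The first claim follows from Eq. (4). For rank $r$ we have $C(\tau)\le r\tau$, so $\theta_\varepsilon\ge2\varepsilon/(r\log d)$ and $\mathcal N_\varepsilon\le r/\theta_\varepsilon$.

(b) For $\tau<v$ we have $\omega(\tau)=0$. Otherwise, list each of the $m\le k$ distinct nonzero tail eigenvalues twice, as $z_1,\dots,z_{2m}$. Put $\pi_j(x)=\prod_{l\le j}(x-z_l)$. For a twin $q$, Eq. (2) gives

$$\Big|\sum_iq_i\pi_j(q_i)-\sum_ip_i\pi_j(p_i)\Big|\le\tau(2\tau)^j,$$

with sums over the tails. The difference is zero for $j=0$.

Apply Newton's formula to $\log x$ at these nodes. For $j\ge1$, a divided difference of the logarithm at $y_0,\dots,y_j$ has modulus $\int_0^\infty\prod_l(s+y_l)^{-1}ds$. So the coefficient of $\pi_j$ has modulus at most $v^{-j}$ for $1\le j<2m$. The remainder has modulus at most

$$v^{-2m}\big(1+\log_+(v/x)\big)\pi_{2m}(x).$$

Here $0\le\pi_{2m}\le\tau^{2m}$ on $[0,\tau]$, and $\sum_ip_i\pi_{2m}(p_i)=0$. Using $x\log_+(v/x)\le x\log d+v/d$, we obtain

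$$|S(q)-S(p)|\le\sum_{j=1}^{2m-1}\tau\Big(\frac{2\tau}v\Big)^j+(2+\log d)\,\tau\Big(\frac{2\tau}v\Big)^{2m}\le(3+\log d)\,\tau\Big(\frac{2\tau}v\Big)^{2k}.$$

The right side bounds $\omega(\tau)$. Setting it equal to $\varepsilon$ gives the claim.

(c) Suppose the tail is nonempty, and let $\bar p\ge s/d$ be its mean. At most $r$ of its entries differ from $s/d$, so $\sum_i(p_i-\bar p)^2\le r\tau^2$. Every twin then has $\sum_i(q_i-\bar p)^2\le(r+1)\tau^2$. Its tail entropy falls short of that of a flat tail by

$$0\le\sum_iq_i\log(q_i/\bar p)\le\sum_i(q_i-\bar p)^2/\bar p .$$

Hence $\omega(\tau)\le rd\tau^2/s$. ∎

The exponent $4/3$ for flat states is exact. Let $6\mid r$ and $d\ge3r/2$. Take the vector with $r/6$ entries equal to $2/r$, with $4r/3$ entries equal to $1/(2r)$, and with zeros elsewhere. It has the same purity as the flat state of rank $r$, and its entropy is larger by $\frac13\log2$. For $j\ge3$, both power sums are at most $(2/r)^{j-1}$, so it is a $(2/r)^{2/3}$-twin. Thus $\mathcal N_\varepsilon\ge(r/2)^{4/3}$ for $\varepsilon\le0.1$.

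### B. The additive term

Let $V=\sum_ip_i(\log p_i+S(p))^2$ be the varentropy. The following is a standard two-point argument.

**Lemma 9 (Sampling noise).** If $V\ge10\varepsilon\log(ed)$, then $\mathrm{OPT}_\varepsilon(\rho)=\Omega(V/\varepsilon^2)$.

*Proof.* Put $s=5\varepsilon/V$ and $q_i=p_i[1-s(\log p_i+S(p))]$ on the support of $p$. This is a probability vector, with relative entropy $D(q\|p)\le\chi^2(q\|p)=s^2V$. Moreover,

$$S(q)-S(p)=sV-D(q\|p)\ge sV/2>2\varepsilon .$$

Realize $p$ and $q$ in the same basis. Consider the event that an optimal estimator stops within $n_0=\mathrm{OPT}_\varepsilon(\rho)$ copies with output within $\varepsilon$ of $S(p)$. It has probability at least $9/10-1/3$ under $p$, and at most $1/3$ under $q$. Pinsker's inequality gives $n_0s^2V=\Omega(1)$. ∎

Suppose now that $V\ge1/\mathrm{polylog}(d/\varepsilon)$. Either Lemma 9 applies, or $\varepsilon^{-2}$ is itself polylogarithmic. In both cases the additive term is absorbed, and Algorithm 1 uses $\tilde O(\mathrm{OPT}_{0.99\varepsilon}(\rho))$ copies.

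## VIII. Conclusion

The moment cutoff determines the number of copies needed to estimate the von Neumann entropy of each individual spectrum, up to logarithms, a small slack in accuracy and an additive $\varepsilon^{-2}$. One algorithm attains this number without prior information. It replaces the product $\hat\lambda_\eta^{-2}\varepsilon^{-2}$ of Ref. [1] by at most a sum. On states with structured heavy tails, it improves on both that bound and the minimax rate by a power of the rank or dimension.

Several questions remain. The additive term may be improvable for states of very small varentropy, and our logarithmic factors are large. Theorem 7 does not refer to entropy, so it gives instance-wise lower bounds for every spectral property. Matching algorithms for Rényi entropies are open, as is the corresponding theory for single-copy measurements.
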